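# NIELSEN METHODS AND CONGRUENCE SUBGROUPS OF MAPPING CLASS GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $k$, the mapping class group of a surface of finite type has a congruence subgroup in which every $k$-generated subgroup embeds in a right-angled Artin group. Such a subgroup is free if it is purely pseudo-Anosov.

## 1. Introduction

The following theorem goes back to M. Gromov [11, 5.3.A]. It was proved by I. Kapovich and R. Weidmann and, for hyperbolic groups, independently by G. Arzhantseva [2].

**Theorem [15].** *For every $k$ there is a constant $C(k)$ such that a $k$-generated group acting on a $\delta$-hyperbolic geodesic space, $\delta>0$, is free as soon as all its nontrivial elements have translation length at least $\delta C(k)$.*

A residually finite hyperbolic group therefore has, for every $k$, a subgroup of finite index whose $k$-generated subgroups are all free. Mapping class groups are residually finite and act on hyperbolic curve graphs, but the theorem does not apply to their finite index subgroups. These contain powers of all Dehn twists, and hence the right-angled Artin group on every finite induced subgraph of the curve complex [18]. The most one can hope for is to replace free groups by subgroups of right-angled Artin groups. We prove that this can be done.

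**Theorem 1.** *Let $S$ be a connected orientable surface of finite type with $\chi(S)<0$, and let $k\ge1$. There is a congruence subgroup $\Gamma=\Gamma(S,k)$ of $\mathrm{Mod}(S)$ such that the following hold for every $k$-generated subgroup $H\le\Gamma$.*

1. *The group $H$ embeds in a finitely generated right-angled Artin group.*
2. *If every nontrivial element of $H$ is pseudo-Anosov, then $H$ is free.*

A congruence subgroup is one containing the kernel of $\mathrm{Mod}(S)\to\mathrm{Out}(\pi_1(S)/K)$ for a characteristic subgroup $K$ of finite index. Nothing is assumed about the generators of $H$, and $H$ may be distorted or not finitely presented. Part (2) does not follow from [15], since $\Gamma$ contains pseudo-Anosov elements whose translation length in the curve graph is bounded in terms of $S$ alone.

Known properties of right-angled Artin groups [1, 8, 13] give the first part of the next statement. The second holds because in genus at least three no finite index subgroup of $\mathrm{Mod}(S)$ embeds in a right-angled Artin group [17, 18].

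**Corollary 2.** *Let $\Gamma=\Gamma(S,k)$.*

1. *Every $k$-generated subgroup of $\Gamma$ is linear over $\mathbb Z$, residually torsion-free nilpotent and bi-orderable. It is either free abelian or maps onto a free group of rank two.*
2. *If $S$ has genus at least three, every finite index subgroup of $\Gamma$ needs more than $k$ generators.*

In particular $\Gamma$ must depend on $k$. Part (2) contrasts with $SL(m,\mathbb Z)$, $m\ge3$, where every finite index subgroup contains a $3$-generated subgroup of finite index [24].

T. Koberda [18] proved that large powers of finitely many given mapping classes lie in a right-angled Artin subgroup. M. Clay, C. Leininger and J. Mangahas [7] and I. Runnels [23] gave versions based on subsurface projections. In these results the exponent depends on the given elements. K. Fujiwara [9] obtained a uniform exponent for two pseudo-Anosov elements. Leininger and D. Margalit [19] showed that any two pure braids commute or generate a free group, as happens in right-angled Artin groups [3]. They also showed that this fails in the homological level $m$ subgroups, so those cannot serve as $\Gamma$.

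We argue by contradiction, starting from $k$-generated subgroups of deeper and deeper congruence subgroups. We describe them by finitely many letters supported on subsurfaces and choose a description of least complexity. A Nielsen argument in the curve graph of each subsurface then shows that there is little cancellation. That argument is a variant of those in [15, 16], carried out with minimal length graphs as in [25]. The ping-pong step follows the idea of [7], and the map to a right-angled Artin group is modeled on that of F. Haglund and D. Wise [12].

The main difficulty is that commuting letters past one another creates new configurations of curves, with no evident bound on their number. We control them in the congruence completion of the mapping class group, using a theorem of M. Boggi [5]. The proof gives no estimate for the index of $\Gamma$.

## 2. Preliminaries

Throughout, $G$ is the pure mapping class group of $S$ and $\pi=\pi_1(S)$. A surface of genus $g$ with $r$ punctures and boundary components has complexity $\xi=3g-3+r$. We assume $\xi(S)\ge1$, since otherwise $G$ is trivial. Curves are simple, essential, non-peripheral and taken up to isotopy. The Dehn twist about $a$ is $T_a$.

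**Definition 3** (Domains). A *domain* is one of the following:

- an annulus, identified with its core $a$, for which we put $\partial a=a$ and $\xi(a)=0$;
- a component $U$, other than a pair of pants, of the complement of a possibly empty multicurve. Its curve graph is $\mathcal C(U)$.

A multicurve *cuts* $Y$ if one of its curves crosses $\partial Y$ or, for non-annular $Y$, lies in $\mathcal C(Y)$. We say that $Y$ is *nested* in $U$, written $Y\subsetneq U$, if it is a proper subdomain. For an annulus this means that its core lies in $\mathcal C(U)$. Distinct domains are *orthogonal* if they can be realized disjointly, and they *overlap* if the boundary of each cuts the other.

If $\partial X$ does not cut $Y$, then $Y\subseteq X$ or $Y$ is orthogonal to $X$. If $\partial X$ cuts $Y$ and $\xi(Y)\le\xi(X)$, then $X$ and $Y$ overlap.

For non-annular $U$, let $G_U$ be generated by the twists about curves of $\mathcal C(U)$, and let $\mathrm{Fix}(U)\le G$ consist of the elements fixing all these curves. The two groups commute, and the image of $G_U$ has finite index in
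$$\Lambda_U=\mathrm{Stab}(U)/\mathrm{Fix}(U).$$
Pants decompositions of $U$ always include $\partial U$. They form finitely many $G_U$-orbits, and we fix one of them, $P_U$.

We write $d_Y(A,B)$ for the diameter of the union of the subsurface projections of two multicurves cutting $Y$. The following facts are standard [4, 6, 20].

**Lemma 4.** *There is a constant $M$, larger than the diameter of the projection of any multicurve, such that the following hold.*

1. *The graph $\mathcal C(U)$ is hyperbolic and unbounded. The group $\Lambda_U$ acts on it acylindrically and has finitely many conjugacy classes of torsion elements.*
2. *The number $d_Y(A,B)$ is bounded in terms of $i(A,B)$.*
3. *If $X,Y$ overlap and $d_X(A,\partial Y)>M$, then $A$ cuts $Y$ and $d_Y(A,\partial X)\le M$.*
4. *If $Y\subsetneq U$, $a,b\in\mathcal C(U)$ and $d_Y(a,b)>M$, then every geodesic $[a,b]$ passes within distance $1$ of each curve of $\partial Y\cap\mathcal C(U)$.*

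Part (3) and induction on $t$ give the next statement.

**Lemma 5.** *Let $Y_1,\dots,Y_l$ be domains, consecutive ones overlapping, and let $A$ cut $Y_1$ and $B$ cut $Y_l$. Put $C_0=A$, $C_t=\partial Y_t$ and $C_{l+1}=B$. If $d_{Y_t}(C_{t-1},C_{t+1})>3M$ for all $t$, then $A$ and $B$ cut every $Y_t$, and*
$$d_{Y_t}(A,C_{t-1})\le M,\qquad d_{Y_t}(B,C_{t+1})\le M.$$

**Convention 6** (The completion). Fix a cofinal sequence $K_1\ge K_2\ge\cdots$ of characteristic finite index subgroups of $\pi$. Let $\Gamma_n$ be the kernel of $G\to\mathrm{Out}(\pi/K_n)$, and let $\check G$ be the closure of $G$ in $\mathrm{Out}(\hat\pi)$. A curve determines a conjugacy class in $\hat\pi$ up to inversion. Let $\check{\mathcal C}$ be the set of $\check G$-translates of these classes. The group $G$ embeds in $\check G$ and the set of curves embeds in $\check{\mathcal C}$; see [5].

The quotients $\pi/K_n$ define a bi-invariant ultrametric on $\check G$ and an invariant ultrametric on $\check{\mathcal C}$. We write $Z_U$ for the closure of $\mathrm{Fix}(U)$ in $\check G$. Thus $Z_U\cap G=\mathrm{Fix}(U)$.

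**Theorem 7** (Boggi [5, Theorem 4.2]). *If $f\in\check G$ maps a multicurve $A$ onto a multicurve $A'$, as subsets of $\check{\mathcal C}$, then $f$ is a limit of elements of $G$ mapping $A$ onto $A'$.*

We need information about crossing curves as well. Homology of finite covers is used for similar purposes in Boggi's work.

**Lemma 8.**

1. *If $f\in\check G$ maps curves $a,b$ to curves $a',b'$, then $i(a,b)=i(a',b')$.*
2. *Let $A,B$ be multicurves in minimal position. A curve homotopic into $A\cup B$ has finite orbit under the subgroup of $\check G$ preserving $A$ and $B$.*
3. *If $a$ crosses $b$ and $T_a^sb=b$ with $s\in\hat{\mathbb Z}$, then $s=0$.*

*Proof.* Realize curves by geodesics and let $S_n$ be the cover corresponding to $K_n$. A *profinite lift* of a point, open arc, curve or subsurface is a compatible choice of a component of its preimage in every $S_n$. For finitely generated $H,H'\le\pi$, the set $HH'$ is profinitely closed in $\pi$ [22], and $\overline H\cap\overline{H'}=\overline{H\cap H'}$ in $\hat\pi$ [21, Corollary 1.2].

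Regard $A\cup B$ as a graph whose vertices are the crossings. We claim:

(∗) A profinite lift of a vertex is determined by the lifts of the two curves through it. A profinite lift of an open edge on $B$ is determined by the lifts of the curve of $B$ and of the component of $S-A$ containing it. The same holds with $A$ and $B$ exchanged.

In the universal cover this follows from convexity. In general, let $\sigma,\sigma'$ be cells in the universal cover such that $\sigma$ and $u\sigma'$ give the same pair, where $u\in\hat\pi$. Let $(R,R')$ be the pair of $\sigma$, with stabilizers $H,H'$. The pair of $\sigma'$ is $(gR,g'R')$, with $g,g'\in\pi$, $ug\in\overline H$ and $ug'\in\overline{H'}$. Hence $g^{-1}g'\in HH'$, so $\sigma'$ is a $\pi$-translate of $\sigma$. We may thus assume $\sigma'=\sigma$. Then $u\in\overline{H\cap H'}=1$, which proves (∗).

Suppose that $f$ maps $A,B$ to multicurves $A',B'$, and represent it by $F\in\mathrm{Aut}(\hat\pi)$. By Theorem 7, $F$ is a limit of automorphisms induced by homeomorphisms taking $A$ to $A'$. A diagonal argument gives an $F$-equivariant, incidence preserving bijection $F_A$ from the profinite lifts of the curves of $A$, of their sides and of the components of $S-A$ to the corresponding lifts for $A'$. Define $F_B$ likewise. Both maps are compatible with the action of $F$ on $H_1(S_n;\hat{\mathbb Z})$, which preserves the intersection form.

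Distinct crossings of two curves correspond to distinct double cosets of cyclic groups. So for large $n$ all crossings of two given lifts in $S_n$ lie over one point of $S$, and have the same sign. Two lifts then cross exactly when their algebraic intersection number is nonzero. Therefore $(F_A,F_B)$ preserves crossing. By (∗) it induces an equivariant bijection between the profinite lifts of vertices. Counting $\hat\pi$-orbits proves (1).

By the rest of (∗), this bijection extends to edges. It descends to an isomorphism $\phi$ of the finite graphs. A closed edge path $c$ lifts to a path from a vertex $v$ to $\gamma v$, where $\gamma\in\pi$ represents $c$. The image path covers $\phi(c)$, and its ends differ by $F(\gamma)$. Hence $fc=\phi(c)$ as conjugacy classes in $\hat\pi$. There are finitely many choices of $\phi$, and curves of $A\cup B$ without crossings are merely permuted. This proves (2).

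For (3), take $n$ large, let $d$ be the degree of the lifts $\tilde a$ of $a$ to $S_n$, and fix a lift $\tilde b$. A lift of $T_a^{ds}$ acts on $H_1(S_n;\hat{\mathbb Z})$ by $y\mapsto y+s\sum_{\tilde a}(\tilde a\cdot y)\tilde a$. It permutes the finitely many classes of oriented lifts of $b$, so its $m$-th power fixes the class of $\tilde b$ for some $m\ge1$. Pairing with $\tilde b$ gives $ms\sum(\tilde a\cdot\tilde b)^2=0$. Hence $s=0$. □

**Definition 9** (Colors). An element $p\in\check G$ will be called a *position*. The *color* of a curve $a$ at $p$ is $pa$. A domain $X$ at $p$ and a domain $X'$ at $p'$ have the same color if $p'^{-1}p$ is a limit of elements of $G$ taking $X$ to $X'$. For annuli the two notions agree by Theorem 7. Two colors are *orthogonal*, or *nested*, if at some position they are the colors of such domains.

A *palette* is a finite set $\Psi\subset\check{\mathcal C}$. A multicurve $A$ is *$\Psi$-visible* at $p$ if $pA\subset\Psi$.

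**Corollary 10.** *Let $\Psi$ be a palette.*

1. *Multicurves that are $\Psi$-visible at a common position have intersection number bounded in terms of $\Psi$.*
2. *For every $m$ there is a palette $\Psi'$ with the following property. If $A,B$ are $\Psi$-visible at $p$, a curve $c$ is homotopic into $A\cup B$, and $i(c,A)+i(c,B)\le m$, then $c$ is $\Psi'$-visible at $p$.*
3. *Distinct domains have distinct colors at any given position. Domains whose colors at a common position are orthogonal, or nested, are themselves orthogonal, or nested. Nesting of colors is transitive.*

*Proof.* Part (1) follows from Lemma 8(1). The pairs $(A,B)$ in (2) therefore form finitely many $G$-orbits. For a fixed pair there are finitely many $c$, and the possible $p$ form finitely many cosets of the subgroup in Lemma 8(2). This proves (2).

If $g_i\to1$ and $g_iX=X'$, then $\partial X=\partial X'$. An element acting trivially on $H_1(S;\mathbb Z/3)$ and preserving a multicurve preserves its complementary components [14]. Hence $X=X'$.

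Next let $X,Y$ be orthogonal or nested, with the same colors at $p$ as $X',Y'$ have at $p'$. By Lemma 8(1), $\partial X'\cup\partial Y'$ is a multicurve. By Theorem 7, $p'^{-1}p=\lim g_i$, where $g_i\in G$ maps $\partial X\cup\partial Y$ onto it. On a subsequence $(g_iX,g_iY)$ is constant, and it equals $(X',Y')$ by the previous paragraph.

Finally, the closure of $\mathrm{Stab}(Y)$ is $\overline{G_Y}Z_Y\mathrm{Stab}(Y)$. So a color nested in that of $Y$ at $p$ is the color of some $V\subsetneq Y$ at a position in $p\overline{G_Y}$. Any $U\supsetneq Y$ has the same color there as at $p$. This proves transitivity. □

**Convention 11** (Limits). Fix a non-principal ultrafilter on $\mathbb N$. From now on, limits and the words "almost all $n$" refer to it. We often suppress the index $n$.

We write $u\approx v$ if the distance between $u$ and $v$ at stage $n$ is at most $\varepsilon_n$, where $\varepsilon_n\to0$ does not depend on the particular words, paths or curves being considered. Since the metrics are invariant ultrametrics, these errors do not accumulate, even in products of unbounded length.

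## 3. Main technical results

For the rest of the paper, $H_n\le\Gamma_n$ is a sequence of $k$-generated groups. Fix a representative of each $G$-orbit of non-annular domains.

**Definition 12** (Systems). A *letter* $x$ is a symbol to which we attach a representative domain $U_x$, a sequence $f_x=f_{x,n}\in G_{U_x}$ with limit $\check f_x$, and a position $q_x$. The inverse letter has data $(U_x,f_x^{-1},q_x\check f_x)$. The *color* of both letters is that of $U_x$ at $q_x$.

A *system* consists of:

- a finite set of letters, closed under formal inversion;
- a palette $\Theta$ containing $P_S$ and all $q_xP_{U_x}$;
- for each color $\check U$ of a letter, a finite connected graph $\Delta_{\check U}$ with a base vertex, whose oriented edges are the letters of that color.

A *tag* selects a vertex in each graph, and the *base tag* selects the base vertices. A letter $x$ can be *read* at a tag if the tag selects the origin of $x$, and selects the base vertex for every color nested in that of $x$. Reading $x$ moves the selected vertex along $x$.

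**Definition 13** (Minimal systems). A *path* at stage $n$ is a sequence of pants decompositions of $S$, each of whose curves is $\approx$ to an element of $\Theta$. Each step is of one of two kinds:

- a *jump* $P\to P'$, with $i(P,P')$ bounded by a fixed constant;
- an *$x$-step* $P\to gf_xg^{-1}P$, where $g\in G$, $gP_{U_x}\subset P$ and $gZ_{U_x}\approx q_xZ_{U_x}$.

The system *carries* $(H_n)$ if, for some choice of error sequence and bound on jumps, the following holds for almost all $n$. For each $h\in H_n$ there is a path from $P_S$ to $hP_S$ whose letters can be read in order, starting and ending at the base tag.

Let $c_d$ be the sum, over all colors $\check U$ of complexity $d$, of the number of edges and the first Betti number of $\Delta_{\check U}$. A system carrying $(H_n)$ is *minimal* if $(c_{\xi(S)},\dots,c_1)$ is lexicographically least.

Minimal systems exist. Indeed, $(H_n)$ is carried by a rose of $k$ letters with $U_x=S$ and $q_x=1$, where the $f_{x,n}$ generate $H_n$.

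**Remark 14.** Informally, colors along a path are correct only up to a small error. We now let the position change slightly at each step, so that they become exactly correct. Corollary 10 then gives bounds that are uniform over words of any length. Changes of position also record large twisting, for which a system has no letters.

Fix a system and positive integers $N_n$ tending to $0$ in $\hat{\mathbb Z}$. A *twist letter* is a pair $(\theta,s)$ with color $\theta\in\Theta$ and $0\ne s\in N_n\hat{\mathbb Z}$. Let $\mathbb A_n$ be the graph product with one infinite cyclic vertex group for each pair $x^{\pm1}$ and one copy of $N_n\hat{\mathbb Z}$ for each $\theta\in\Theta$. Two vertex groups commute when their colors are orthogonal.

A *state* is a position $p$ together with a tag. Letters act partially on states, as follows.

- A *chart* for $x$ at $p$ is an element $g\in G$ with $pg\in q_xZ_{U_x}$. It is unique modulo $\mathrm{Fix}(U_x)$. If a chart exists and $x$ can be read, then $x$ is *available*, with domain $gU_x$. Crossing it changes the tag as above and replaces $p$ by $pg\check f_xf_x^{-1}g^{-1}$. There $gf_x$ is a chart for $x^{-1}$, which leads back.
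- A twist letter $(\theta,s)$ is available if $\theta=pa$ for a curve $a$, which is then its domain. Crossing it replaces $p$ by $pT_a^s$.

A word is *admissible* at a state if its letters can be crossed in turn. Admissible words have the following properties.

**(A1)** Crossing a letter with domain $Y$ multiplies the position on the right by an element $\approx1$ of the closure of $G_Y$, or of $\langle T_Y\rangle$ for an annulus. It preserves the colors of curves not cutting $Y$, and of domains containing $Y$ or orthogonal to it. The multicurve $\partial Y$ is $\Theta$-visible before and after. For non-annular $Y$, a pants decomposition of $Y$ is $\Theta$-visible at each of the two positions.

**(A2)** Consecutive letters with orthogonal colors have orthogonal domains, by Corollary 10(3). Neither affects the availability of the other, so they can be exchanged without changing their domains or the final state. We call this a *shuffle*. Cancelling inverse letters and merging twist letters of one color also preserve admissibility and the final state. By the normal form theorem for graph products [10], every admissible word can be replaced by an admissible reduced word, and the final state depends only on the initial state and the element of $\mathbb A_n$.

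**(A3)** Multiplying all positions on the right by $g\in G$ preserves admissibility and applies $g^{-1}$ to charts and domains. If all domains of a word lie in $U$, multiplying on the right by an element of $Z_U$ preserves admissibility, charts and domains.

Let $L_n\subset\mathbb A_n$ consist of the elements represented by admissible words leading from the position $1$ to a position $h^{-1}\in G$, with the base tag at both ends. By (A2) and (A3), $L_n$ is a subgroup and $w\mapsto h$ is a homomorphism $\varphi_n:L_n\to G$.

**Theorem 15.** *For a minimal system carrying $(H_n)$, the integers $N_n$ can be chosen so that, for almost all $n$, the homomorphism $\varphi_n$ is injective and its image contains $H_n$.*

*Proof of Theorem 1.* If the theorem fails, choose $k$-generated groups $H_n\le\Gamma_n$, each violating (1) or (2). By Theorem 15, for almost all $n$ we may regard $H_n$ as a subgroup of $L_n$. Being finitely generated, it lies in a graph product of finitely generated subgroups of the vertex groups. These are free abelian, so (1) holds for $H_n$.

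Suppose that $H_n$ is purely pseudo-Anosov. For a vertex group $E$ we have a splitting
$$\mathbb A_n=\mathbb A'*_{\mathbb A''}(\mathbb A''\times E),$$
where $\mathbb A'$ is generated by the other vertex groups and $\mathbb A''$ by those commuting with $E$. Consider the subtree of the Bass–Serre tree spanned by the $H_n$-orbit of the vertex $\mathbb A'$. Up to $H_n$, each of its edges has stabilizer $u\mathbb A''u^{-1}$, where $uy$ is admissible at $(1,\text{base tag})$ for some letter $y\in E$. Let $Y$ be the domain of $y$ in this word.

Suppose that $w\in H_n\cap u\mathbb A''u^{-1}$. The reduced form of $u^{-1}wu$ consists of letters commuting with $y$, so crossing it leaves the domain of $y$ unchanged. By (A3), $\varphi_n(w)Y=Y$. If $Y\ne S$ this forces $w=1$, and if $Y=S$ then $\mathbb A''=1$.

Thus $H_n$ acts on this subtree with trivial edge stabilizers. Each vertex stabilizer is conjugate into $\mathbb A'$ or embeds in $E$. In the latter case it is torsion-free abelian and purely pseudo-Anosov, hence cyclic. Apply these actions successively, for all $E$, to the resulting free factors. No nontrivial element is conjugate into $\mathbb A'$ for every $E$, so $H_n$ is free. This contradicts the choice of $H_n$. □

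Injectivity of $\varphi_n$ will come from large subsurface projections.

**Definition 16** (Taut triples). Let $\Psi\supset\Theta$ be a palette and let $w$ be a reduced admissible word from $p$ to $p'$. Let $A$ be $\Psi$-visible at $p$ and $B$ be $\Psi$-visible at $p'$. A letter is *initial* if it can be shuffled to the front of $w$, and *terminal* if it can be shuffled to the end. The triple $(A,w,B)$ is *taut* if $A$ cuts the domain of every initial letter and $B$ cuts the domain of every terminal letter.

By (A1), any such triple can be *tightened*. That is, $w$ shuffles to $w^-w^0w^+$, where $A$ cuts no domain of $w^-$, $B$ cuts no domain of $w^+$, and $(A,w^0,B)$ is taut.

**Proposition 17.** *Let the system be minimal. For every palette $\Psi\supset\Theta$ and every $D>0$, the following holds for almost all $n$. If $(A,w,B)$ is taut and $w$ is nonempty, there are domains $Y_1,\dots,Y_l$ of letters of $w$, with $l\ge1$, such that:*

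1. *both $A$ and $B$ cut every $Y_t$, and $d_{Y_t}(A,B)>D$;*
2. *the multicurve $\partial Y_1$ is $\Theta$-visible at the start of $w$, and $\partial Y_l$ is $\Theta$-visible at its end. For each $t<l$, the multicurves $\partial Y_t$ and $\partial Y_{t+1}$ are $\Theta$-visible at a common position.*

We call such a sequence a *$D$-chain*. List the non-annular colors of letters as $\check U_1,\check U_2,\dots$ in order of nondecreasing complexity. A word has *level $j$* if it uses only twist letters and the first $j$ of these colors. Let $\mathbf P(j)$ denote Proposition 17 for words of level $j$.

**Lemma 18.** *Assume $\mathbf P(j)$, and fix a non-annular domain $U$ and a position $q$. For almost all $n$, no nonempty reduced admissible word of level $j$, with all its domains contained in $U$, leads from $q$ to a position in $qZ_U$.*

*Proof.* The same finitely many curves of $\mathcal C(U)$ are $\Theta$-visible at all positions in $qZ_U$. Choose $a\in\mathcal C(U)$ crossing all of them. For such a word $w$, the triple $(a,w,a)$ would be taut for the palette $\Theta\cup\{qa\}$. This would give a domain $Y$ with $d_Y(a,a)>M$, which is impossible. □

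*Proof of Theorem 15, assuming Proposition 17.* Injectivity is Lemma 18 with $U=S$ and $q=1$. It remains to turn paths into admissible words.

For each jump $P\to P'$ we claim that there is a position $p\approx1$ at which $P$ and $P'$ are $\Theta$-visible. For each $x$-step from $P$, given by $g$, we claim that there is $p\approx1$ at which $P$ is $\Theta$-visible and $g$ is a chart.

Indeed, the pairs $(P,P')$ and $(g\mathrm{Fix}(U_x),P)$ form finitely many $G$-orbits. Write the given pair as the image of an orbit representative under $\gamma\in G$. The required conditions for that representative define a compact subset of $\check G$, and $\gamma$ satisfies them up to an error tending to zero. By compactness, $\gamma\approx\gamma'$ for some $\gamma'$ in this subset. Take $p=\gamma'\gamma^{-1}$. In the case of an $x$-step, the next pants decomposition is $\Theta$-visible after crossing $x$, by (A1).

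Now suppose that a pants decomposition $P$ is $\Theta$-visible at two positions $p,p'\approx1$. Since $\Theta$ is finite, $p^{-1}p'$ fixes $P$. By Theorem 7 it lies in the closure of $\mathrm{Stab}(P)$. The twists about $P$ generate a subgroup of finite index in $\mathrm{Stab}(P)$, so the twist homomorphism from $\hat{\mathbb Z}^P$ to this closure is open. There are finitely many orbits of $P$. Hence, if $N_n\to0$ slowly enough,
$$p^{-1}p'=\prod_{a\in P}T_a^{s_a}\qquad\text{with all }s_a\in N_n\hat{\mathbb Z}.$$

Thus the positions chosen for consecutive steps are joined by twist letters. The same applies at the two ends, because $P_S$ is $\Theta$-visible at $1$ and $hP_S$ is $\Theta$-visible at $h^{-1}\approx1$. So every $h\in H_n$ lies in the image of $\varphi_n$. □

## 4. Auxiliary lemmas

The first lemma shows that twist letters produce large annular projections.

**Lemma 19.** *For every palette $\Psi$ and every $D$ there is a neighborhood $O$ of $0$ in $\hat{\mathbb Z}$ with the following property. Suppose that a multicurve $A$ and a curve $a$ are $\Psi$-visible at $p$, and that a curve $b$ is $\Psi$-visible at $p'=p\prod_{c\in A}T_c^{s_c}$. If $\alpha\in A$ crosses $a$ and $b$, and $0\ne s_\alpha\in O$, then $d_\alpha(a,b)>D$.*

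*Proof.* Suppose $d_\alpha(a,b)\le D$. All bounds and palettes below depend only on $\Psi$ and $D$.

Both $A$ and $b$ are $\Psi$-visible at $p'$, so $(A,b)$ lies in one of finitely many $G$-orbits. In the subsurface filled by $A\cup b$, extend $A$ to a pants decomposition and remove $\alpha$. This leaves a domain $W$ of complexity one with $\alpha\in\mathcal C(W)$. Choose another curve $b'\in\mathcal C(W)$. These choices can be made with bounded intersection numbers, so $d_\alpha(a,b')$ is bounded. By Corollary 10(2), the multicurve $A'=A\cup\partial W$ and the curve $b'$ are visible at $p'$ for a larger palette. Then $A'$ is also visible at $p$.

Hence $(A',a)$ lies in one of finitely many orbits. The curves of $W$ having bounded intersection with $\alpha$ form finitely many $\langle T_\alpha\rangle$-orbits. The bound on $d_\alpha(a,b')$ therefore bounds $i(a,b')$. Since $a$ crosses $\alpha$, every curve of $W$ is homotopic into $A'\cup a$.

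By Corollary 10(2), both $pb'$ and $p'b'=pT_\alpha^{s_\alpha}b'$ now lie in a fixed palette. If $O$ is small they must coincide, contrary to Lemma 8(3). □

The next lemma turns words back into paths. A *path in a domain* is defined as in Definition 13, using pants decompositions of that domain.

**Lemma 20.** *Let $x$ be a letter of the system and $U=U_x$. There is a palette $\Psi$ with the following property. Let $w$ be an admissible word starting at $q_x$, with all its domains nested in $U$. Let $B\subset\mathcal C(U)\cup\partial U$ be a multicurve that is $\Theta$-visible at the end of $w$.*

1. *The multicurve $B$ extends to a pants decomposition $P$ of $U$ that is $\Psi$-visible at the end of $w$.*
2. *For every $g\in G$ with $gZ_U\approx q_xZ_U$, there is a path in $gU$ from $gP_U$ to $gP$ using the palette $\Psi$ and the non-twist letters of $w$.*

*Proof.* We may assume $\partial U\subset B$. We add one curve at a time, enlarging the palette at most $\xi(U)$ times. Let $W$ be a component of $U-B$ that is not a pair of pants. Go back to the position just after the last letter not orthogonal to $W$, or to the start if there is no such letter. From then on, the colors of the curves in $\mathcal C(W)\cup\partial W$ do not change.

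At this position some $\Theta$-visible curve $c$ cuts $W$. Indeed, we may take the core of that letter, a curve of the pants decomposition given by (A1), or, at the start, a curve of $P_U$. A curve in the projection of $c$ to $W$ is homotopic into $c\cup\partial W$ and has bounded intersection with both. By Corollary 10(2), its color lies in a fixed palette. Add it to $B$. This proves (1).

For (2), apply (1) just before each letter $y$ of $w$. If $y$ has chart $\gamma$, extend $\gamma P_{U_y}$ to a visible pants decomposition $P'$ of $U$. Then $\gamma f_y\gamma^{-1}P'$ is visible after $y$. If $y$ is a twist letter, extend its core; the result stays visible after $y$. Two decompositions visible at one position differ by a jump, by Corollary 10(1). Every position along $w$ is $\approx q_x$, so applying $g$ to this sequence gives the required path. □

We now come to the Nielsen argument; compare [15, 16].

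**Lemma 21.** *Let a group $\Lambda$ act acylindrically on a hyperbolic graph $X$, and let $\Delta$ be a finite connected graph. For each $n$, let $F_n$ be the fundamental group of a graph of groups over $\Delta$ with trivial edge groups and torsion-free vertex groups. Let $V_n$ be the vertex set of its Bass–Serre tree. Suppose that $F_n\to\Lambda$ is injective on vertex groups, and that $(Q_t)_{t\in V_n}$ is an equivariant family of nonempty sets of vertices of $X$, quasiconvex with a constant independent of $n$. Then one of the following holds.*

1. *The numbers $\inf_{t\ne t'}d(Q_t,Q_{t'})$ tend to infinity.*
2. *There is $D$ such that, for almost all $n$, some $F_n$-tree with vertex set $V_n$ and trivial edge stabilizers has an edge $[t,t']$ of one of two kinds:*
   - *(a) $d(Q_t,Q_{t'})\le D$;*
   - *(b) $t'=ft$, where $f\in F_n$ moves a vertex of $X$ by at most $D$.*

   *This tree has as many orbits of edges as $\Delta$ has edges.*

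*Proof.* Consider cofinite $F_n$-trees with trivial edge stabilizers, whose vertices are those of $V_n$, called *marked*, and some extra free orbits. Realize the edges equivariantly by geodesics of $X$. We require that an end at $t\in V_n$ lie in $Q_t$, and that all ends at an extra vertex coincide.

Choose the tree and the realization to minimize the total length of the edge orbits. Extra vertices of valence at most two can be removed without increasing length. The quotient has the same first Betti number as $\Delta$, so it has boundedly many edges. We may assume that it is independent of $n$. Call an edge *short* if its length is bounded for almost all $n$, and *long* otherwise.

**Case 1.** The short edges of the quotient contain a circuit, or an arc joining marked vertices. Choose an embedded such path with no marked vertices in its interior, and choose an edge $e$ in it. Extend its other edges to a spanning forest with exactly one marked vertex in each component. Collapse the preimage of this forest. Then $e$ gives (2a) if the path has marked ends, and (2b) otherwise.

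**Case 2.** Each component of the short subgraph, including isolated vertices, is a tree with at most one marked vertex. Call the components of its preimage *nodes*. For a node $\nu$, put $Q_\nu=Q_t$ if it contains a marked vertex $t$. Otherwise let $Q_\nu$ be the image of one of its vertices. The constants $R_i$ below do not depend on $n$.

Let $e=[o,o']$ be a long edge leaving $\nu$. Then
$$d(o,Q_\nu)\le R_0,\qquad d(o',Q_\nu)\ge|e|-R_0.$$
For a marked node the second inequality holds because otherwise we could slide $e$ to the marked vertex and shorten it. Thus $e(s)$ has distance $s\pm R_0$ from $Q_\nu$. By the usual properties of nearest point projection to a quasiconvex set,
$$d(z,o')\ge d(z,o)+|e|-R_1\qquad\text{for }z\in Q_\nu.$$
For the same reason, a second long edge $e'=[u,u']$ leaving $\nu$ with $d(o,u)\ge R_1$ satisfies
$$d(o',u')\ge|e|+d(o,u)+|e'|-R_1.\tag{†}$$

We claim that (†), with a larger constant, also holds when $d(o,u)<R_1$. Otherwise we can choose distinct $e,e'$ that fellow travel for lengths tending to infinity.

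If these oriented edges lie in different orbits, subdivide $e$ within its first third, far along the fellow traveling part. Slide the initial end of $e'$ to the new vertex. This reduces the total length, a contradiction.

If $e'=be$, then $\nu$ is marked and $b$ is a nontrivial element of its vertex group. For each fixed $j$, the edges $e$ and $b^je$ also fellow travel for lengths tending to infinity. Since $b$ preserves distance to $Q_\nu$, we get $d(e(s),b^je(s))\le R_2$, with $R_2$ independent of $j$. For any fixed $J$, this holds for all $j\le J$ on a common interval of values of $s$ whose length tends to infinity. As $b$ has infinite order in $\Lambda$, this contradicts acylindricity. The claim follows.

Now let $t\ne t'$. Join a point of $Q_t$ to a point of $Q_{t'}$ by the long edges of $[t,t']$, connected by geodesics. There is at least one long edge. Our inequalities show that this path is a local $(1,R_3)$-quasigeodesic on a scale tending to infinity. It is therefore a uniform global quasigeodesic [15, Lemma 6], and (1) holds. □

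## 5. Proof of Proposition 17

Throughout this section the system is minimal. We prove $\mathbf P(j)$ by induction on $j$.

**Lemma 22.** *The statement $\mathbf P(0)$ holds.*

*Proof.* Order the letters of $w$ by declaring $y<y'$ if $y$ precedes $y'$ in every shuffle. Take a longest chain $y_1<\dots<y_l$, with cores $a_1,\dots,a_l$. Consecutive letters of this chain can be made adjacent. They do not commute and $w$ is reduced, so their cores cross and are $\Theta$-visible at a common position. Since $y_1$ is initial and $y_l$ is terminal, some $a_0\in A$ crosses $a_1$ and some $a_{l+1}\in B$ crosses $a_l$.

Regard $y_0$ and $y_{l+1}$ as the beginning and the end of $w$. The letters strictly between $y_{t-1}$ and $y_{t+1}$ in our order are pairwise incomparable, since the chain is longest. Shuffle $w$ so that exactly these letters stand between $y_{t-1}$ and $y_{t+1}$. Their cores form a multicurve containing $a_t$. Lemma 19 gives $d_{a_t}(a_{t-1},a_{t+1})>D+3M$ for almost all $n$. By Lemma 5, $a_1,\dots,a_l$ is a $D$-chain. □

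**Convention 23.** Assume $\mathbf P(j-1)$. Put $\check U=\check U_j$ and let $U$ be its representative domain. For a letter $x$ of color $\check U$, let $R_x$ be the set of states reached from $(q_x,\text{base tag})$ by admissible words with domains nested in $U$. These words have level $j-1$. Let $Q_x\subset\mathcal C(U)$ consist of the curves that are $\Theta$-visible at some state of $R_x$.

We define a groupoid $\mathcal B$ whose objects are the letters of color $\check U$. There are arrows from $x$ to $y$ only if $x$ and $y$ have the same origin in $\Delta_{\check U}$. In that case they are the elements $b\in\Lambda_U$ that are charts for $y$ at some state of $R_x$ with the base tag. By (A3), these form a groupoid under multiplication, and $bQ_y=Q_x$.

Form a groupoid $\mathcal F$ by freely adjoining to $\mathcal B$ an arrow $x$ from the object $x$ to the object $x^{-1}$, with inverse the arrow $x^{-1}$. Map $\mathcal F$ to $\Lambda_U$ by $x\mapsto f_x$. We use the same notation for an arrow and its image. By (A1), every arrow $\ell$ from $x$ to $y$ satisfies
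$$q_x\ell Z_U\approx q_yZ_U.\tag{‡}$$

**Lemma 24.** *For almost all $n$, the vertex groups of $\mathcal B$ are torsion-free and the sets $Q_x$ are quasiconvex with a constant independent of $n$.*

*Proof.* By (‡), an element $b$ of a vertex group satisfies $bc\approx c$ for all $c\in\mathcal C(U)$. Each of the finitely many conjugacy classes of nontrivial torsion elements of $\Lambda_U$ moves some curve by a definite distance in $\check{\mathcal C}$. This proves the first assertion.

Given $a,a'\in Q_x$, join states where they are visible by a reduced word with domains nested in $U$, and tighten. If the result is empty, $d(a,a')$ is bounded by Corollary 10(1). Otherwise $\mathbf P(j-1)$ gives an $M$-chain. From the boundary of each of its domains choose a curve in $\mathcal C(U)$. These curves belong to $Q_x$, and they form a sequence from $a$ to $a'$ with bounded steps. By Lemma 4(4), each is within distance $1$ of any geodesic $[a,a']$. So this geodesic lies in a bounded neighborhood of $Q_x$. □

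Minimality is used only in the next lemma.

**Lemma 25.** *For every $D$ and almost all $n$, every arrow $\ell$ of $\mathcal F$ from $x$ to $y$ that is not in $\mathcal B$ satisfies $d(Q_x,\ell Q_y)>D$.*

*Proof.* Each component of $\mathcal F$ gives a graph of groups with trivial edge groups. Its vertices are components of $\mathcal B$ and its edges are letters. The underlying graph is the same for almost all $n$. The vertices of the Bass–Serre tree are the cosets $\ell\mathcal B$ of arrows from a fixed object. To such a coset assign $\ell Q_y$, where $y$ is the end of $\ell$. Lemma 21 applies, by Lemma 24. If its first alternative holds in every component, we are done.

Otherwise let $m$ be the number of edges of $\Delta_{\check U}$. The second alternative gives arrows $\ell_1,\dots,\ell_m$ that generate $\mathcal F$ together with $\mathcal B$. We may assume that $\ell_i$ goes from $x_i$ to $y_i$, independently of $n$. Moreover, one of the following holds:

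- (a) the distance $d(Q_{x_m},\ell_mQ_{y_m})$ is bounded;
- (b) we have $x_m=y_m$, and $\ell_m$ moves some curve of $\mathcal C(U)$ a bounded distance.

We will construct a smaller system carrying $(H_n)$. Replace the edges of $\Delta_{\check U}$ by $m$ edges, the $i$-th joining the origin of $x_i$ to that of $y_i$. The graph remains connected, so its Betti number is unchanged. We may add finitely many elements to the palette and finitely many letters of complexity less than $\xi(U)$. For every color of such complexity, old or new, we use a graph with one vertex.

Say that an arrow $\ell$ from $x$ to $y$ is *realized* if, whenever $g\in G$ and $gZ_U\approx q_xZ_U$, the new system has a path in $gU$ from $gP_U$ to $g\ell P_U$. Its letters of color $\check U$ must trace a path from the origin of $x$ to that of $y$. By (‡), realized arrows are closed under products and inverses, with uniform errors. The arrows of $\mathcal B$ are realized by Lemma 20.

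For $i<m$, write $\ell_i=f_ic_i$ in $\Lambda_U$, with $f_i\in G_U$ and $c_i$ independent of $n$. Label the $i$-th edge by the letter $(U,f_i,q_{x_i})$. One step and one jump realize $\ell_i$.

To treat $\ell_m$, we use the following observation. *Let $P,P'$ be pants decompositions of $U$, depending on $n$, at bounded distance in $\mathcal C(U)$. After the permitted additions, $gP$ and $gP'$ are joined by a path using only letters of smaller complexity, for all $g$ with $gZ_U\approx q_{x_m}Z_U$.*

If $\xi(U)=1$, follow a geodesic by jumps. If $\xi(U)>1$, following a geodesic reduces us to boundedly many pairs of decompositions that differ only inside one domain $W\subsetneq U$. Let $W_0$ be its representative. For suitable $\gamma\in G$ and $f\in G_{W_0}$, the two decompositions of $W$ have bounded intersection with $\gamma P_{W_0}$ and $\gamma fP_{W_0}$ respectively. Use two jumps and the new letter $(W_0,f,q_{x_m}\lim\gamma)$. In either case only boundedly many curves $c$ occur, and we add the colors $q_{x_m}\lim c$ to the palette. This proves the observation.

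In case (a), choose $a\in Q_{x_m}$ and $a'\in Q_{y_m}$ with $d(a,\ell_ma')$ bounded. Lemma 20 gives paths from $gP_U$ to a decomposition containing $ga$, and from $g\ell_mP_U$ to one containing $g\ell_ma'$. Join their ends using the observation. After contracting the $m$-th edge, or deleting it if it is a loop, we have realized $\ell_m$. The number of edges has dropped and the Betti number has not increased.

In case (b), choose $f\in G_U$ such that $fP_U$ and $\ell_mfP_U$ are at bounded distance. Replace the $m$-th edge, which is a loop, by an edge to a new vertex, labeled by $(U,f,q_{x_m})$. To realize $\ell_m$, cross this letter, apply the observation, and cross the inverse letter from $g\ell_mfP_U$ to $g\ell_mP_U$. The last step is allowed by (‡). The number of edges is unchanged and the Betti number has dropped.

In both cases all arrows of $\mathcal F$ are now realized, including the old letters. In each old path, replace every step of color $\check U$ by the corresponding path in its domain, keeping the curves outside that domain. The condition on tags is preserved. So the new system carries $(H_n)$. It has smaller $c_{\xi(U)}$ and the same $c_d$ for $d>\xi(U)$, contrary to minimality. □

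*Proof of Proposition 17.* It remains to deduce $\mathbf P(j)$ from $\mathbf P(j-1)$. Fix $\Psi$ and $D$, and put $D'=D+3M$. Let $(A,w,B)$ be taut of level $j$. We may assume that
$$w=u_0x_1u_1\cdots x_mu_m,\qquad m\ge1,$$
where the $x_i$ have color $\check U$ and the $u_i$ have level $j-1$. Let $X_i$ be the domain of $x_i$. Put $C_0=A$, $C_i=\partial X_i$ and $C_{m+1}=B$.

Tighten each triple $(C_i,u_i,C_{i+1})$, so that $u_i=u_i^-u_i^0u_i^+$. Since $(A,w,B)$ is taut, $u_0^-$ and $u_m^+$ are empty. The domains of $u_{i-1}^+$ and of $u_i^-$ are nested in $X_i$ or orthogonal to it.

If $u_i^0$ is nonempty, it has a $D'$-chain by $\mathbf P(j-1)$. In particular $C_i$ and $C_{i+1}$ cross. If $u_i^0$ is empty and $0<i<m$, then $X_i$ and $X_{i+1}$ have color $\check U$ at a common position, so they are equal. Divide the $x_i$ into maximal *blocks* $x_r,\dots,x_s$ such that $u_i^0$ is empty for $r\le i<s$. Each block has a single domain $X$, and the domains of consecutive blocks overlap.

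**Claim.** For almost all $n$ and every block, $C_{r-1}$ and $C_{s+1}$ cut $X$, and $d_X(C_{r-1},C_{s+1})>D'$.

By (A3) we may assume that $X=U$ and that $1$ is a chart for $x_r$. For $r\le i<s$, shuffle $u_i$ into a word $v_i$ with domains nested in $U$, followed by a word with domains orthogonal to $U$. The second word changes the position only by an element of $Z_U$, and it does not affect the tag at colors nested in $\check U$. At those colors the tag selects base vertices whenever some $x_i$ is read. By transitivity of nesting, only those colors matter for reading $v_i$.

It follows that the chart of $x_{i+1}$ is obtained from that of $x_i^{-1}$ by multiplying on the right by an arrow $b_i\in\mathcal B$. If $x_{i+1}=x_i^{-1}$, then $v_i$ is nonempty because $w$ is reduced, and $b_i\ne1$ by Lemma 18. Hence
$$\ell=x_rb_r\cdots b_{s-1}x_s$$
is a reduced product in $\mathcal F$ and does not lie in $\mathcal B$. By Lemma 25, the distance between $Q_{x_r}$ and $\ell Q_{x_s^{-1}}$ tends to infinity, uniformly over all blocks.

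We show that $C_{r-1}$ projects within bounded distance of $Q_{x_r}$. Let $p$ be the position between $u_{r-1}^0$ and $u_{r-1}^+$. There is a multicurve $E$ that is $\Psi$-visible at $p$, such that $E$ and $C_{r-1}$ cut $X$ and $d_X(C_{r-1},E)\le M$:

- If $u_{r-1}^0$ is nonempty, let $Y$ be the last domain of its chain. It is cut by $\partial X$ and $\xi(Y)\le\xi(X)$, so it overlaps $X$. Take $E=\partial Y$ and apply Lemma 4(3).
- If $u_{r-1}^0$ is empty, then $r=1$ and some initial letter of $w$ has domain contained in $X$. Thus $A$ cuts $X$, and we take $E=A$.

Some curve of $Q_{x_r}$ is also $\Theta$-visible at $p$. To see this, read $u_{r-1}^+$ backwards, taking the letters nested in $U$ first. Choose a curve of $\mathcal C(U)$ in the boundary of the last nested domain, or in $P_U$ if there is none. The remaining letters preserve its color.

By Corollary 10(1) and Lemma 4(2), the distance from the projection of $C_{r-1}$ to $Q_{x_r}$ is therefore bounded in terms of $\Psi$. Symmetrically, $C_{s+1}$ cuts $X$ and projects within bounded distance of $\ell Q_{x_s^{-1}}$. This proves the Claim.

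Now apply Lemma 5 to the domains of the blocks. Both $A$ and $B$ cut each such domain $X$, and
$$d_X(A,B)>D'-2M,\qquad d_X(A,C_{s+1})>D'-M.$$

Next let $Y$ belong to the chain of a nonempty $u_i^0$. We show that $A$ cuts $Y$ and $d_Y(A,C_i)\le M$. This is clear for $i=0$. For $i>0$, the letter $x_i$ ends a block with domain $X$, and $Y$ overlaps $X$. Since $d_Y(\partial X,C_{i+1})>D'$, Lemma 4(3) gives $d_X(\partial Y,C_{i+1})\le M$. Hence
$$d_X(A,\partial Y)>D'-2M>M,$$
and a second application of Lemma 4(3) proves the assertion. Symmetrically, $B$ cuts $Y$ and $d_Y(B,C_{i+1})\le M$. Thus $d_Y(A,B)>D'-2M>D$.

Finally, list the chains of the nonempty $u_i^0$ and the domains of the blocks in their order along $w$. We have verified condition (1) of Proposition 17 for this list. Condition (2) follows from the same condition for the chains, since $\partial X_i$ is $\Theta$-visible throughout $u_{i-1}^+$ and $u_i^-$, and $u_0^-$ and $u_m^+$ are empty. So the list is a $D$-chain. This proves $\mathbf P(j)$ and completes the proof of Proposition 17. □
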